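\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Qb}{\mathbb Q}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}

\begin{document}
\title[Catalytic equations and the Brownian sphere]{Positive equations with one catalytic variable and the Brownian sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Positive non-linear equations with one catalytic variable have the same counting exponent $5/2$ as planar maps. We show that they also have the same geometry. Such an equation enumerates terms, and every term defines a planar map in a canonical way. For equations of arbitrary order, under irreducibility and aperiodicity assumptions, we prove that the map of a random term of size $n$, with distances divided by $n^{1/4}$, converges to a constant multiple of the Brownian sphere.
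\end{abstract}

\maketitle

\section{Introduction}

Catalytic variables go back to Tutte's work on planar maps \cite{Tu}. They have since been used for many objects that are not maps at first sight, such as Tamari intervals, lambda terms and parking processes on trees. We consider equations of the form
\begin{equation}\label{eq:main}
M(z,u)=zQ\left(u,M,\Delta M,\dots,\Delta^kM\right),\qquad \Delta F(z,u)=\frac{F(z,u)-F(z,0)}u,
\end{equation}
where $Q(u,\alpha_0,\dots,\alpha_k)$ is a polynomial with non-negative coefficients. We write $M(z,u)=\sum_pM_p(z)u^p$. By a theorem of Bousquet-M\'elou and Jehanne \cite{BMJ} the solution is algebraic.

A basic example is $M=z(u+M^2+\Delta M)$, which counts planar lambda terms and also planar triangulations \cite{Ze}. The non-zero coefficients of $M_0(z)$ are of order $z_0^{-n}n^{-5/2}$, and this exponent is shared by non-linear equations in general. Drmota, Noy and Yu \cite{DNY} proved this for $k=1$. Drmota and Hainzl \cite{DH} treated $k=2$ under an additional condition and conjectured the general case, which was settled by Contat and Curien \cite{CC}. The latter authors also showed that the underlying labelled trees converge to the Brownian growth-fragmentation tree, an object that occurs inside the Brownian sphere.

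For planar maps the exponent is only one aspect of a stronger form of universality. Le Gall \cite{LG13} and Miermont \cite{Mi} proved that uniform quadrangulations (and, in \cite{LG13}, triangulations) with distances divided by $n^{1/4}$ converge to the Brownian sphere. Many other classes have the same limit, see for example \cite{AA,BJM,St}. The proofs typically use a bijection with labelled Galton--Watson trees together with invariance under a change of the root, or they transfer the result from a related class.

It is natural to ask whether a general equation \eqref{eq:main} only shares an exponent with planar maps, or whether it describes the same random surface. The purpose of this paper is to prove the second alternative, for every order $k$. We use neither of the two tools just mentioned for the general equation. The maps that it defines depend on an exploration from the root, and the context-free description of Duchi and Schaeffer \cite{DS} concerns the case $k=1$.

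The proof has three parts. First we read a term from a marked node towards the root. The geodesics to the root then become the orbits of a random monotone map of the integers, and we show that the distances to the root have a universal limit (Sections~\ref{sec:steps} and~\ref{sec:height}). Next we exclude horizontal shortcuts, up to a logarithmic factor, by an induction over scales (Section~\ref{sec:hor}). Finally we remove this factor by an argument in the Brownian sphere (Section~\ref{sec:proof}).

Several ideas come from earlier work. The random walk along a branch, and the asymptotic input, are due to \cite{CC}. The closure of a term into a map appears in \cite{Ze,DS}. Describing geodesics by a branching process that runs towards the root goes back to Krikun \cite{Kr}, see also \cite{CLG,MS}, and slices are used as obstacles in \cite{LGL}. The comparison of a subsequential limit with the Brownian metric follows the plan of \cite{LG13,Mi}. Optimal Lipschitz constants and good annuli at many scales are used by Gwynne and Miller \cite{GM} and by Miller and Qian \cite{MQ}.

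\section{Main results}

We first describe the objects that are counted by \eqref{eq:main}. We write every monomial of $Q$ as a word in the letters $u,\alpha_0,\dots,\alpha_k$, and we share its coefficient equally among all rearrangements. A \emph{term} is a word, called its root \emph{node}, in which every letter $\alpha_j$ is filled with a term of flux at least $j$. The \emph{flux} is the sum of the contributions of the letters: $u$ contributes $1$, and $\alpha_j$ filled with a term of flux $p$ contributes $p-j$. The \emph{size} $N$ is the total number of nodes, and the \emph{weight} is the product of their coefficients. Thus $[z^nu^p]M$ is the total weight of the terms of size $n$ and flux $p$.

A \emph{disk} is a planar map whose outer face is bounded by a path $v_0,\dots,v_p$, written from left to right, and by one more edge $v_pv_0$, the \emph{base}. We associate with every term of flux $p$ a disk with a path of length $p$, using two operations.
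\begin{itemize}
\item The operation $\Delta$ applies to a disk with $p\ge1$ and draws a new base $v_{p-1}v_0$. It encloses a triangle and \emph{removes} $v_p$ from the path. We call $v_0$ the \emph{parent} of $v_p$, and the old base a \emph{tree edge}.
\item At a node we replace each letter $u$ by a single edge, and each letter $\alpha_j$ by the disk of its term after $j$ operations $\Delta$. We glue the paths end to end, with all bases on the same side, and draw a new base on that side. This encloses the \emph{face of the node}.
\end{itemize}
The disks that occur during the construction are called \emph{subdisks}. A term of flux $0$ gives a map on the sphere whose outer face is a loop at a vertex $o$. Its dual is the syntax tree of the term, in which every $\Delta$ is joined to the last free $u$ below it.

Let $\m_n$ be the map of a random term of flux $0$ and size $n$, chosen with probability proportional to its weight, and let $d$ be its graph distance. A node \emph{owns} the corners of its face and of the triangles made by the operations $\Delta$ of its word. Choosing a uniform node and then a uniform corner that it owns defines a probability measure $\mu_n$ on the corners, and hence on the vertices.

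We make the standing assumptions of \cite{CC}, with a slightly stronger form of aperiodicity. The dependency graph has an edge $p\to p'$ if $M_{p'}$ occurs in the equation for $M_p$.
\begin{enumerate}[({A}1)]
\item $Q$ is non-linear in $(\alpha_0,\dots,\alpha_k)$.
\item For some $p_0$ the dependency graph on $\{p\ge p_0\}$ is strongly connected, and there is an edge from $0$ to some $p\ge1$.
\item $M_0$ has a unique dominant singularity, and for every $p$ we have $[z^n]M_p>0$ for all large $n$.
\end{enumerate}

Let us recall the limit object. Let $\mathbf e$ be a normalized Brownian excursion, and let $(\mathcal T,d_e)$ be the tree that it codes. Let $Z$ be Brownian motion indexed by $\mathcal T$. We shift the time cyclically to the unique minimum of $Z$ and subtract this minimum. Then $D^*$ is the largest pseudo-metric on $[0,1]$ that vanishes on $\{d_e=0\}$ and satisfies
\[
D^*(s,t)\le Z_s+Z_t-2\min_{[s,t]}Z\qquad(s\le t).
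\]
The \emph{Brownian sphere} $(\mathcal S,D^*,\mathrm{vol})$ is the quotient of $[0,1]$, with the image of Lebesgue measure. The function $Z$ is the distance to the point $o$ that corresponds to time $0$.

\begin{theorem}\label{Th1}
Let $k\ge1$, and suppose that $Q$ has non-negative coefficients and satisfies (A1)--(A3). Then there is a constant $\gamma>0$ such that
\[
\left(\m_n,\ \frac{d}{\gamma n^{1/4}},\ \mu_n\right)\longrightarrow(\mathcal S,D^*,\mathrm{vol})
\]
in distribution for the Gromov--Hausdorff--Prokhorov topology, as $n\to\infty$.
\end{theorem}

In particular, the diameter of $\m_n$ and the distances between any number of random nodes have limit laws on the scale $n^{1/4}$, and these depend on $Q$ only through $\gamma$. We do not treat periodic equations or systems of equations.

\begin{example}\label{ex1}
For every $k\ge1$ the theorem applies to $M=z(u+M+M^2+\Delta^kM)$. The terms are planar lambda terms with extra unary nodes, in which the abstractions come in blocks of $k$.
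\end{example}

\begin{example}\label{ex2}
Let $Q=\Phi(u+\alpha_1)$ with $\Phi(x)=1+x+x^2+x^3$. Here the maps are coded by simple labelled trees. We will use this equation to identify the limit.
\end{example}

Both examples are continued in Section~\ref{sec:ex}. We rely on the following results \cite[Theorem~1, Corollary~3, Theorem~4]{CC}.

\begin{proposition}[Contat and Curien]\label{prop:CC}
Under (A1)--(A3) there are positive constants $z_0,u_0,b,c,c'$ with
\[
[z^n]M_0\sim cz_0^{-n}n^{-5/2},\qquad M_p(z_0)\sim c'u_0^{-p}p^{-5/2}.
\]
Let $\Pb_p$ be the law on terms of flux $p$ that is proportional to the weight times $z_0^N$. Then $N/p^2\to b\xi$ in distribution as $p\to\infty$, where the law of $\xi$ does not depend on $Q$.
\end{proposition}

Here $\xi$ is the mass of the Brownian growth-fragmentation tree. It is positive and not constant \cite{BBCK}.

We close this section with some deterministic facts. The \emph{line} of a vertex is the sequence of its ancestors, and its \emph{height} $h$ is the length of this line. The tree edges form a spanning tree. The other edges are dual to a tree on the faces, whose paths we call \emph{dual paths}. For two corners let $K(c,c')$ be the largest possible minimal height of a path between them.

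\begin{lemma}\label{le:geo}
\begin{enumerate}[(a)]
\item We have $h=d(o,\cdot)$. In every subdisk $h\ge h(v_0)$, and $h\le h(v_0)+1$ on its path.
\item A dual path visits a given subdisk at most once.
\item Up to a bounded error, $K(c,c')$ equals the minimal height on the dual path from $c$ to $c'$. It also equals, up to a bounded error, the height of the vertex $v_0$ of the last common ancestor of the nodes that own $c$ and $c'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By induction from the root, $h$ is non-decreasing along the path of a subdisk and $h(v_p)\le h(v_0)+1$. Indeed, undoing a node passes to subpaths, and undoing $\Delta$ appends a vertex of height $h(v_0)+1$. Every edge is a base or lies on a path, so $h$ changes by at most $1$ along it. The line of an inner vertex of a subdisk reaches its path.

(b) The lines of the boundary vertices avoid the interior of the subdisk. A dual path that left and came back would separate one of them from $o$.

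(c) An edge crossed by the dual path forms, with the lines of its endpoints, a cycle that separates $c$ from $c'$ and is not higher than the edge. Conversely, the faces of the dual path contain a path from $c$ to $c'$. The second claim follows from (a), since a path that leaves a subdisk meets its boundary.
\end{proof}

From now on $R=n^{1/4}$, and $c,C$ denote positive constants that may change from line to line.

\section{Steps and Arcs}\label{sec:steps}

\subsection{The random walk}
We multiply the coefficient of every word by $z_0u_0^e$, where $e$ is the number of its letters $u$ minus the sum of the indices of its letters $\alpha_j$. This does not change the law of $\m_n$. The terms of flux $p$ now have total weight $w(p)\sim cp^{-5/2}$.

A \emph{step} is a word with one distinguished letter $\alpha_j$ in which all other letters $\alpha_i$ are filled. Inserting a term of flux at least $j$ first removes $j$ vertices at the right end of its path. It then adds $\lambda$ edges on the left and $\rho$ edges on the right, and increases the size by $\sigma$. We set $X=\lambda+\rho-j$. The \emph{shape} of a step consists of the word, the distinguished letter and the fluxes of the other terms.

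The weights of the steps sum to $1$, and $\E X=0$. This is contained in \cite{CC}, and can be checked as follows. Let $F(u)=\sum w(p)u^p$, and let $J(u)$ be the sum of $u^X$ over all weighted steps. Differentiating the equation two and three times gives
\[
(1-J)F''=O(1),\qquad (1-J)F'''=3J'F''+O(1)\qquad(u\uparrow1).
\]
Since $F''\to\infty$ and $F'''\sim F''/(2(1-u))$, this forces $J(1)=1$ and $J'(1)=0$. By (A1) we have
\[
v:=\E\lambda=\E(j-\rho)>0,\qquad \E e^{-\theta X}\ge1+c\theta^{3/2}\quad(0<\theta\le1).
\]

Now start from a term of flux $S_0$, apply independent steps, and put $S_t=S_{t-1}+X_t$. A time $t$ is \emph{legal} if $j_s\le S_{s-1}$ for all $s\le t$. A term of flux $p$ with a marked node is the same thing as an initial term together with a sequence of steps that ends at a legal time with $S_t=p$.

For $\mu\ne0$ with $0\le\Re\mu\le1$ and $|\Im\mu|\le\pi$, we define
\[
\varpi_\mu=\left|\E[e^{-\mu\sigma}\mid\text{shape}]\right|,\qquad G_\mu(p)=\E\Big[\sum_{t\text{ legal}}\ \prod_{s\le t}\varpi_\mu(s)\,\Big|\,S_0=p\Big].
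\]

\begin{lemma}\label{le:walk}
\begin{enumerate}[(a)]
\item $\sum_{p\le x}w(p)\E_pN\le C\sqrt x$ for $x\ge1$.
\item $1-\E\varpi_\mu\ge c|\mu|^{3/4}$ and $G_\mu(p)\le C\min\left(|\mu|^{-3/4},(p+1)|\mu|^{-1/4}\right)$.
\item The number of legal visits to $0$ has a geometric tail, uniformly in $S_0=p$. Its mean $G(p)$ has a positive limit as $p\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f(s)=1-e^{-\theta(s+k)}$, so that $0\le f(s)\le\theta(s+k)$ for $s\ge-k$. For every function $\varpi\in[0,1]$ of a step,
\begin{equation}\label{eq:f}
f(s)-\E[\varpi f(s+X)]=1-\E\varpi+e^{-\theta(s+k)}\left(\E[\varpi e^{-\theta X}]-1\right).
\end{equation}

(a) Take $\varpi=1$ and $\theta=1/x$, and sum \eqref{eq:f} along the walk. The expected number of legal times with $S_t\le x$ is at most $C(S_0+1)\sqrt x$. Now sum with respect to $w(S_0)$.

(b) Let $\delta$ be small and fixed. For small $\mu$ and $\delta\le p|\mu|^{1/2}\le2\delta$ we have $|\E_pe^{-\mu N}|\le1-c$, because $\xi$ is positive and not constant. A step contains such a term with probability at least $c|\mu|^{3/4}$. For the other values of $\mu$ we use (A3) and compactness. Thus $\kappa=1-\E\varpi_\mu\ge c|\mu|^{3/4}$, and clearly $G_\mu\le1/\kappa$. For small $\kappa$ and $\theta=C\kappa^{2/3}$ we have $\E[\varpi_\mu e^{-\theta X}]\ge1+c\theta^{3/2}-e^{\theta k}\kappa\ge1$. Then \eqref{eq:f} gives $\kappa G_\mu(p)\le\theta(p+k)$.

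(c) At $0$ the next step is illegal with positive probability. For $p\ge k$ the walk is legal until it first goes below $p$, so $G$ satisfies the renewal equation of the descending ladder height. This height is bounded, and it is aperiodic since $X$ takes all large values. Hence $G(p)$ converges. The limit is positive because, by (A2), the flux $0$ can be reached from arbitrarily large $p$.
\end{proof}

\subsection{The parent map}
We number the vertices of the initial path from right to left by $0,\dots,S_0$. The vertices that are added on the left get the next numbers, and those added on the right get no number. Put
\[
A_t=S_0+\sum_{s\le t}\lambda_s,\quad B_t=\sum_{s\le t}(j_s-\rho_s),\quad \tau_i=\min\{t:B_{t-1}+j_t>i\},\quad \ph(i)=A_{\tau_i-1}.
\]
The left end of the path after step $t$ is $A_t$. As long as the steps are legal, vertex $i$ is removed in step $\tau_i$ and its parent is $\ph(i)$. So lines are orbits of the non-decreasing map $\ph$. At the first illegal step the left end becomes a fixed point of $\ph$, and all these orbits end there.

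An \emph{arc} is an interval $[a,b]$ with $a\le b\le\ph(a)$. It is \emph{full} if $b=\ph(a)$. Its \emph{row} $l$ is $[\ph^l(a),\ph^l(b)]$, with \emph{width} $g_l=\ph^l(b)-\ph^l(a)$, and its \emph{sides} are the orbits of $a$ and $b$. The arc \emph{dies} at $T=\min\{l:g_l=0\}$. The steps of a row $[a',b']$ are those with $\tau_{a'}\le t<\tau_{b'}$. The \emph{volume} $V_l$ is the sum of $\sigma$ over the steps of the rows $0,\dots,l-1$.

Let $\mathcal F_i$ be generated by the steps before $\tau_i$ and by $j_{\tau_i}$. The \emph{phase} at $i$ is $(j_{\tau_i},i-B_{\tau_i-1})$, and it takes finitely many values. Given the phase, the increments of $\ph$ and of the volume after $i$ are independent of $\mathcal F_i$. Both ends of a row are known when its lower end is reached. All estimates below are uniform in the phase. They therefore also hold for a \emph{controlled arc}, in which the phase at the lower end of each row is reset in an arbitrary way that depends on the past.

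For small $\theta,\mu\ge0$, not both zero, let $\psi=\psi(\theta,\mu)$ be the positive root of
\[
\E\, e^{-\theta\lambda-\mu\sigma+\psi(j-\rho)}=1,
\]
and let $\psi(0,0)=0$.

\begin{lemma}\label{le:lap}
Uniformly in $g_0\ge1$ we have $\E g_1=g_0+O(1)$, the row $0$ has $g_0/v+O(1)$ steps on average, and
\begin{equation}\label{eq:row}
\E\, e^{-\theta g_1-\mu V_1}=e^{-\psi g_0}\left(1+O(\theta+\mu^{3/4})\right).
\end{equation}
Moreover, as $r\to\infty$ and locally uniformly in $x,y\ge0$,
\begin{gather*}
r^2\psi(x/r^2,y/r^4)=x-\frac{\Psi_y(x)+o(1)}r,\\
\Psi_y(x)=c\int_0^\infty\left(e^{-x\ell}\,\E e^{-yb\xi\ell^2}-1+x\ell\right)\ell^{-5/2}\,d\ell .
\end{gather*}
\end{lemma}

\begin{proof}
For $\theta=x/r^2$ and $\mu=y/r^4$ the sum $r^3\sum_pw(p)(e^{-\theta p}\E_pe^{-\mu N}-1+\theta p)$ is a Riemann sum for a multiple of the integral, by Proposition~\ref{prop:CC}. The range $p\le\eps r^2$ contributes $O(\sqrt\eps)$ by Lemma~\ref{le:walk}(a). Given the word, the other terms of a step are independent, and the cross terms in their product are $O(r^{-4})$. The linear terms in the equation for $\psi$ add up to $v(\psi-\theta)$. This gives the expansion, and also $\psi=O(\theta+\mu^{3/4})$.

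The sum of $j-\rho$ over the steps of the row is $g_0+O(1)$, and the sum of $\lambda$ is $g_1$. So the first two claims are Wald's identity. The product of the factors $e^{-\theta\lambda-\mu\sigma+\psi(j-\rho)}$ is a martingale that is bounded up to step $\tau_b$. At the steps $\tau_a$ and $\tau_b$ we condition on $j$, which changes the mean of the factor by $O(\theta+\mu^{3/4})$. Optional stopping gives \eqref{eq:row}.
\end{proof}

\begin{lemma}\label{le:ext}
We have $\E T\le C\sqrt{g_0}$, $\ \E g_l=g_0+O(\sqrt{g_0})$, and $\Pb(T>l)\le Cg_0/l^2$.
\end{lemma}

\begin{proof}
For small $\theta$ we have $\theta/2\le\psi(\theta,0)\le\theta-c\theta^{3/2}$. Insert \eqref{eq:row} into $\sqrt g=c\int_0^\infty(1-e^{-\theta g})\theta^{-3/2}d\theta$. This yields $\E\sqrt{g_1}\le\sqrt{g_0}-c+O(g_0^{-1/2})$.

For bounded $g_0$ we have $\Pb(g_1=0)\ge c$. Indeed, by putting the distinguished letter first we can have $\lambda=0$ for any given $j$. Since $X<0$ is possible, there is also a step with $\lambda=0$ and $\rho<j$, and we can repeat it until $b$ is removed.

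Thus, for large $C$, the quantity $\sqrt{g_l}+C\mathbf 1_{g_l>0}$ decreases on average by at least $c$ in every row before $T$. This proves the first claim, and the second follows from Lemma~\ref{le:lap}. By the first two claims and the Cauchy--Schwarz inequality,
\[
\Pb(T>2l)\le\frac Cl\,\E\sqrt{g_l}\le\frac Cl\sqrt{g_0\Pb(T>l)}.
\]
Induction over powers of two gives the third claim.
\end{proof}

Let $\theta=x/r^2$ and $\mu=y/r^4$, and put $\theta_0=\theta$ and $\theta_{l+1}=\psi(\theta_l,\mu)$. By Lemma~\ref{le:lap}, $r^2\theta_{\lfloor sr\rfloor}$ tends to the solution $U_s(x,y)$ of $\partial_sU=-\Psi_y(U)$ with $U_0=x$. In \eqref{eq:row} we make an error $O(r^{-2})$ for every row before $T$. Hence
\begin{equation}\label{eq:iter}
\left|\E\, e^{-\theta g_l-\mu V_l}-e^{-\theta_lg_0}\right|\le Cr^{-2}\sqrt{g_0}\qquad(l=O(r)).
\end{equation}
The same argument applies to the joint transform of several arcs that subdivide a full arc. So, after rescaling, these arcs converge to independent copies of a $3/2$-stable continuous-state branching process with its volume.

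We also need a substitute for independence at a fixed scale.

\begin{lemma}\label{le:prod}
Let $I_1,\dots,I_m$ be subarcs of a row with disjoint interiors. Let $E_i$ be an event that depends on the increments of $\ph$ in finitely many rows of $I_i$, and that has probability at most $q$ for every control. Then $\E(1+\alpha)^{\#\{i:E_i\}}\le(1+\alpha q)^m$ for $\alpha\ge0$.
\end{lemma}

\begin{proof}
Let $q_i$ be the supremum, over all future controls, of the probability of $E_i$ given the rows of $I_i$ revealed so far. Reveal all rows in increasing order. Each row changes only one $q_i$ and does not increase its mean. So $\prod(1+\alpha q_i)$ is a supermartingale.
\end{proof}

\subsection{Fixing the size}
Let $\Qb$ be the finite measure under which we choose an initial term according to its weight, a uniform corner $x$ owned by its root node, and independent steps. The vertex of $x$, or else its parent, has a number $a$. The rows of $x$ are those of the full arc $[a,\ph(a)]$. Row $l$ has height $h(x)-l+O(1)$. Since $\sum pw(p)<\infty$, Lemma~\ref{le:ext} gives
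\begin{equation}\label{eq:Q}
\Qb[g_l]\le C,\qquad\Qb(T>l)\le Cl^{-2}.
\end{equation}
Let $\Pb^{(n)}$ be the law of $\m_n$ with a corner $x$ chosen according to $\mu_n$.

\begin{lemma}\label{le:fix}
If $E$ depends on the rows $0,\dots,l-1$ of $x$ and $s\ge3$, then
\[
\Pb^{(n)}\left(E,\ h(x)\ge l+2s\right)\le CR^6s^{-4}\,\Qb(E,\ T>l).
\]
\end{lemma}

\begin{proof}
The terms of size $n$ and flux $0$ with a marked node have total weight $\sim cR^{-6}$. Given the first $l$ rows, we bound the weight of the completions that have size $n$ and at least $s$ further rows. The rows depend only on the shapes. So by Fourier inversion and Lemma~\ref{le:walk}(c), this weight is at most $C\int_{-\pi}^\pi P(\vartheta)\,d\vartheta$. Here $P(\vartheta)$ is the probability of surviving $s$ further rows when every new step also kills with probability $1-\varpi_{i\vartheta}$.

Let $L=\lceil C|\vartheta|^{-1/4}\rceil$. If $L$ consecutive rows all have width at least $L^2$, they contain at least $L^3/k-2$ new steps. By Lemma~\ref{le:walk}(b), one of the first so many steps kills with probability at least $c_1>0$. If one of the rows is narrower, then by Lemma~\ref{le:ext} the arc dies within $C_1L$ more rows with probability at least $1-c_1/2$. So each group of $(C_1+1)L$ rows is survived with probability at most $1-c_1/2$. Hence $P(\vartheta)\le Ce^{-cs|\vartheta|^{1/4}}$, and the integral is $O(s^{-4})$.
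\end{proof}

\section{The Height Function}\label{sec:height}

We walk around the spanning tree, starting at the outer face, and spend time $\mu_n(c)$ at every corner $c$. Let $c(t)$ be the corner at time $t\in[0,1]$. We set $Z_n(t)=h(c(t))$ and $K_n(s,t)=K(c(s),c(t))$, and we interpolate these functions continuously, which changes them by $O(1)$. In the continuum, let $K(s,t)$ be the minimum of $Z$ on the segment $[\![s,t]\!]$ of $\mathcal T$.

\begin{proposition}\label{prop:snake}
There is $\gamma>0$ such that $(Z_n,K_n)/(\gamma R)\to(Z,K)$ in distribution for the uniform topology.
\end{proposition}

We prove tightness, and then show that the limit does not depend on $Q$.

\begin{lemma}\label{le:tight}
The sequence $(Z_n,K_n)/R$ is tight.
\end{lemma}

\begin{proof}
Fix one side of the line of $x$, and let $s\ge s'$ with $s'$ large. Split the rows between $s$ and $2s$ into groups of $C_0s'$ rows. If the first row of a group has width at most $s'^2$, we call the group successful if the full arc dies in it. Otherwise take the subarc of width $s'^2$ next to the line, on the chosen side. We call the group successful if this subarc dies in it with volume at least $\delta s'^4$. By \eqref{eq:iter} and Lemma~\ref{le:ext} we can choose $C_0$ and $\delta$ such that every group has conditional success probability at least $c$. With \eqref{eq:Q} and Lemma~\ref{le:fix} we get
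\[
\Pb^{(n)}\left(h(x)\ge5s,\ \text{no success}\right)\le C(R/s)^6e^{-cs/s'}.
\]

Suppose that $h(x)\ge5s$ and some group is successful. Then the full arc survives, and the two sides of the subarc merge and enclose the node faces of its steps. So the walk around the tree, started at $x$ towards the chosen side, needs time at least $cs'^4/n$ to descend by $5s$.

For $\eta\ge1/n$ take $s'=\lceil CR\eta^{1/4}\rceil$, and use both sides. Integrating over $s$ gives
\[
\E\int_0^{1-\eta}\left|\frac{Z_n(t+\eta)-Z_n(t)}R\right|^{14}dt\le C\eta^{(14-6)/4}=C\eta^2 .
\]
For $\eta<1/n$ this holds because $Z_n$ is $Cn$-Lipschitz. The Garsia--Rodemich--Rumsey inequality now gives the tightness of $Z_n/R$. Finally, $|K_n(s,t)-K_n(s',t)|$ is bounded by the oscillation of $Z_n$ on $[s,s']$, up to $O(1)$.
\end{proof}

Consider a term of any flux with finitely many marked corners. Its \emph{configuration} consists of the following data:
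\begin{itemize}
\item the flux and the size $N$;
\item the positions where the lines of the marks reach the path, and the lengths of the lines up to there;
\item for any two marks, the corresponding length for the vertex $v_0$ of their last common ancestor;
\item the left-to-right order of marks whose lines have merged.
\end{itemize}
We measure sizes in units of $n$, positions in units of $R^2/\sqrt b$, and lengths of lines in units of $\beta R$. We choose $\beta$ such that the constant $c$ in $\Psi$ becomes $1$. In these units the limit in \eqref{eq:iter} does not depend on $Q$.

A continuous configuration is a segment with marks and the same data. It is \emph{non-degenerate} if the marks are interior points, and unmerged marks are distinct. It evolves as follows. We close the segment into a circle, and the arcs between consecutive marks evolve as independent copies of the limit process in \eqref{eq:iter}. Their volumes are added to $N$, and all lengths of lines grow at unit speed. When an arc dies, its two ends merge in their order along the arc.

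Let $\mathcal K(\omega,\cdot)$ be the measure obtained by running the configuration $\omega$ for a time chosen according to Lebesgue measure, and then cutting the circle at a point chosen according to length. Let $\mathcal K_0(\omega,\cdot)$ be the law of the configuration when the whole circle dies. Finally, define $\mathcal N$ like $\mathcal K$, with one mark, but with the length $Y$ and the volume $V$ at time $s$ governed by the measure $\mathbf n_s$ that satisfies $\mathbf n_s(1-e^{-xY-yV})=U_s(x,y)$.

\begin{lemma}\label{le:ker}
Let $\omega_t$ be the rescaled configuration after $t$ steps, and give it the weight $e^{-N}$, where $N$ is its rescaled size. The following weak limits of weighted measures hold, with positive constants $c$ that depend only on $Q$.
\begin{enumerate}[(a)]
\item If $\omega_0\to\omega$ and $\omega$ is non-degenerate, then $R^{-3}\E\sum_{t\text{ legal}}\delta_{\omega_t}\to c\,\mathcal K(\omega,\cdot)$.
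\item In the same situation, $\E\sum_{t\text{ legal},\,S_t=0}\delta_{\omega_t}\to c\,\mathcal K_0(\omega,\cdot)$.
\item With the single mark $x$, we have $R^{-1}\Qb\sum_{t\text{ legal}}\delta_{\omega_t}\to c\,\mathcal N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $a_1<\dots<a_m$ be the numbers of the marked positions. We consider the arcs $[a_1,a_2],\dots,[a_m,\ph(a_1)]$. By the law of large numbers the last one has width $S_0-a_m+a_1+o(R^2)$. By \eqref{eq:iter} the widths and volumes converge in the sense of finite-dimensional distributions. The death times converge jointly with them, because by Lemma~\ref{le:ext} an arc of width $o(R^2)$ dies within $o(R)$ rows. The limiting death times are distinct, so the order of merging converges too.

Let $[a,\ph(a)]$ be a row of the full arc, of width $O(R^2)$. By the law of large numbers we have, in probability and uniformly for $i$ in this row,
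\[
\ph(i)-\ph(a)=i-a+o(R^2),\qquad\tau_i-\tau_a=(i-a)/v+o(R^2).
\]
During the row the path contains $o(R^2)$ vertices without a number, and the size grows by $o(n)$. So the configuration at step $\tau_i$ is asymptotically the circle of this row, cut at $i$, and the cut is distributed according to length divided by $v$. No mass is lost, since the mean number of steps is the width divided by $v$, up to $O(1)$.

It remains to sum over the rows. The rescaled widths are uniformly integrable, because their means converge to the mean of the limit by Lemma~\ref{le:ext}. The rows after $HR$ contribute at most $CR^{-3}\sup_pG_{1/n}(p)\,\Pb(T>HR)=O(H^{-2})$.

(b) Stop at the first time $t_\eps$ with $S_t\le\eps R^2$. By Lemma~\ref{le:ext} and \eqref{eq:iter}, the number of rows and the size that are added afterwards are small on the scales $R$ and $n$, with probability tending to $1$ as $\eps\to0$. With such a probability all marks have also merged before $t_\eps$. So the configurations at $t_\eps$, at the visits to $0$, and at the death of the full arc are all close. Since $S_{t_\eps}\ge\eps R^2-k$, the claim follows from Lemma~\ref{le:walk}(c).

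(c) By Lemma~\ref{le:lap} and \eqref{eq:Q} the increments of $\Qb[g_l]$ are summable, so $\Qb[g_l]\to c_0$. We have $c_0>0$ by Lemma~\ref{le:ext}, because $g_0$ is unbounded. Moreover $\Qb[\sqrt{g_l}]\to0$ by \eqref{eq:Q}. Apply \eqref{eq:iter} from a fixed row $l_0$ on, let $n\to\infty$, and then let $l_0\to\infty$. This gives
\[
R^2\,\Qb\left[1-e^{-xg_l/R^2-yV_l/n}\right]\to c_0U_s(x,y)\qquad(l=\lfloor sR\rfloor).
\]
These functions are concave in $x$, so their derivatives converge as well. Thus the law of $(g_l/R^2,V_l/n)$ under $g_l\Qb$ tends to $c_0Y\mathbf n_s$, which has the same total mass $c_0$. Now we argue as in (a). By \eqref{eq:Q} the rows before $\eps R$ contribute $O(\eps)$, and those after $HR$ contribute $O(H^{-2})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:snake}]
Mark $m\ge3$ corners. Each mark carries the weight $n\mu_n$ of its corner, that is, the reciprocal of the number of corners that its node owns. Let $f$ be a bounded continuous function of the order of the marks, of their rescaled heights, and of the rescaled heights of their last common ancestors. For $\Re\zeta=1$ and $|\Im\zeta|\le\pi n$, let $W_n(\zeta)$ be the weighted sum of $fe^{-\zeta N/n}$ over all marked terms of flux $0$.

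The marked nodes and their last common ancestors form a reduced tree with $l\le m$ leaves and at most $m-1$ inner vertices. Between its vertices the term consists of sequences of steps, and $f$ depends on these only through their shapes. We apply Lemma~\ref{le:walk} with $\mu=\zeta/n$. The sequence above the top vertex contributes $O(1)$. The sequence above any other leaf contributes at most $\sum w(p)G_\mu(p)\le C|\mu|^{-1/4}$, and the one above any other inner vertex at most $C|\mu|^{-3/4}$. Since $l/4+3(m-2)/4\le m-3/2$, we get
\begin{equation}\label{eq:dom}
|W_n(\zeta)|\le CR^{4m-6}|\zeta|^{3/2-m}.
\end{equation}
For fixed $\zeta$, only binary reduced trees with $m$ leaves contribute to this order.

For these trees we proceed from the leaves to the top. A leaf is described by Lemma~\ref{le:ker}(c). At a branching node two configurations are concatenated. The rest of this node has finite total weight, and its effect on the rescaled data is negligible. In the limit the concatenation is almost surely non-degenerate, so we can apply Lemma~\ref{le:ker}(a), or (b) at the top. These kernels have bounded mass by Lemma~\ref{le:walk}, so the limits can be composed. All binary trees give the same product of constants. Hence
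\[
R^{6-4m}W_n(\zeta)\to c_m(Q)\,W(\zeta),
\]
where $W$ is built from $\mathcal N$, $\mathcal K$, $\mathcal K_0$ and $f$, and does not depend on $Q$.

The contribution of the terms of size exactly $n$ is $\frac1{2\pi n}\int_{-\pi n}^{\pi n}e^{1+is}W_n(1+is)\,ds$. By \eqref{eq:dom} we may pass to the limit under the integral. For $f=1$ this contribution is $\sim cR^{4m-10}$ by Proposition~\ref{prop:CC}. Taking the quotient, we see that the mean of $f$ for $m$ independent corners of $\m_n$ has a limit that does not depend on $Q$.

By Lemma~\ref{le:geo}(c) we now know, for any subsequential limit of $(Z_n,K_n)/(\beta R)$, the joint law of its values at $m$ uniform times and of the order of these times. As $m\to\infty$ this determines the law of the limit. So the limit exists and is the same for all $Q$. For Example~\ref{ex2} it is a multiple of $(Z,K)$, as we show independently in Section~\ref{sec:ex}.
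\end{proof}

\section{Horizontal Distances}\label{sec:hor}

Let $D_n(s,t)=d(c(s),c(t))$. Following the two lines gives $D_n(s,t)\le Z_n(s)+Z_n(t)-2\min_{[s,t]}Z_n+O(1)$. So $D_n/R$ is tight. We pass to a subsequence and assume that, almost surely and uniformly,
\[
(Z_n,K_n,D_n)/(\gamma R)\to(Z,K,D).
\]
After enlarging the probability space, $(Z,K)$ comes from a tree $(\mathcal T,d_e)$. We evaluate $d_e$ and $D^*$ at corners through their times.

\begin{lemma}\label{le:chord}
Uniformly, any two corners of a face are at $d_e$-distance $o(1)$. The dual path from $c(s)$ to $c(t)$ converges to $[\![s,t]\!]$, traversed in order. Moreover $|Z_s-Z_t|\le D(s,t)\le D^*(s,t)$.
\end{lemma}

\begin{proof}
The walk around the tree crosses every other edge twice, and we call the pair of these times a chord. Let $a<b$ be a limit of chords. Then $K(a,b)=Z_a$, and by Lemma~\ref{le:geo}(c) we have $K(s,t)\le Z_a$ whenever $s\in(a,b)$ and $t\notin[a,b]$. Suppose that $d_e(a,b)>0$. Every interior point of $[\![a,b]\!]$ is visited at two such times $s$ and $t$, so
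\[
Z_s=K(s,t)\le Z_a=K(a,b)\le Z_s .
\]
Then $Z$ would be constant on a segment, which is impossible. Hence $d_e(a,b)=0$.

The faces have bounded degree, and neighbouring corners of a face are either consecutive or the ends of a chord. This gives the first claim. The dual path crosses exactly the edges whose chords separate $s$ from $t$, in their nested order. This gives the second claim.

If $d_e(s,t)=0$, then all corners on the dual path have times close to one of the at most three times of this point of $\mathcal T$. Corners with close times are at distance $o(R)$, and neighbouring faces touch. So $D(s,t)=0$. Together with the upper bound on $D_n$ this gives $D\le D^*$. The lower bound follows from Lemma~\ref{le:geo}(a).
\end{proof}

Our aim is a bound in the other direction.

\begin{proposition}\label{prop:log}
Almost surely $D^*\le CD\log^5(1/D)$ for all pairs of points for which $D$ is sufficiently small.
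\end{proposition}

Let $H$ be the graph on the non-negative integers with the edges $\{i,i+1\}$ and $\{i,i'\}$ for $\ph(i)\le i'\le\ph(i+1)$. An edge of $H$ changes the row by at most $2$. Since $\ph$ is monotone, it cannot jump over an orbit of $\ph$.

Give step $t$ the index $i$ for which $\tau_i\le t<\tau_{i+1}$. Send each numbered vertex to its number, and each other vertex to the index of the step that created it. The numbered vertices that belong to a step of index $i$ lie in $(i-k,i+1]$ or in $[\ph(i),\ph(i+1)]$. A vertex that it adds on the right is removed by a step of index at most $i+k$. So all vertices of a step, including those inside its other terms, are sent to within distance $k+1$ of its index. Hence a path of length $\ell$ among these vertices projects to a path of length at most $(2k+2)\ell$ in $H$.

We call an arc of width $r^2$ a \emph{barrier} if its rows $0,\dots,6r$ have positive width, and no path of $H$ inside these rows with length less than $\delta r$ joins its two sides.

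\begin{lemma}\label{le:bar}
There are $q>0$, $0<\delta\le1/8$ and $r_0$ such that, for all $r\ge r_0$, every controlled arc of width $r^2$ is a barrier with probability at least $q$.
\end{lemma}

\begin{proof}
Take $\theta=r^{-2}$ and $\mu=0$ in \eqref{eq:iter}, so that $c\le r^2\theta_l\le1$ for $l\le6r$. The process $\exp(-\theta_{6r-l}g_l)$ is a martingale up to a total error $O(1/r)$. Put $\eps=c/2$. By optional stopping, some row $l\le6r$ has width less than $\eps r^2$ with probability at most $e^{-c/2}+O(1/r)$. So there are $q>0$ and $r_0\ge8$ such that, for $r\ge r_0$, all these widths are at least $\eps r^2$ with probability at least $2q$.

Let $B$ be a large integer and $\delta=1/(Br_0)$. For $r_0\le r<Br_0$ we have $\delta r<1$, and there is nothing more to prove. For larger $r$ we use induction with $r'=\lfloor r/B\rfloor$. A path of length less than $\delta r$ has its rows within a range of $r'$. So it lies in one of $O(B)$ fixed bands of $6r'+1$ consecutive rows.

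If the first row of a band has width at least $\eps r^2$, it contains $\lfloor\eps B^2\rfloor$ disjoint subarcs of width $r'^2$. By induction and Lemma~\ref{le:prod}, at least $q\eps B^2/4$ of them are barriers, except with probability $e^{-cB^2}$. A path in the band that joins the two sides crosses all of these. So its length is at least $(q\eps B^2/4)\delta r'\ge\delta r$. If $B$ is large, the exceptional probabilities add up to at most $q$.
\end{proof}

We call a corner $x$ \emph{$(r,L)$-regular} if its row $r$ has the following two properties. Every interval of width $Lr^2$ contains two barriers with disjoint interiors, and every interval of width at most $Lr^2$ has at most $C_1L$ different images under $\ph^r$.

Cut row $r$ into blocks of width $r^2$, and apply Lemma~\ref{le:prod} twice: to the blocks, using Lemma~\ref{le:bar}, and to the arcs of width $1$, which survive $r$ rows with probability $O(r^{-2})$. For large $C_1$, each run of $L\pm1$ consecutive blocks fails with probability at most $Ce^{-cL}$. By \eqref{eq:Q} the mean number of runs is $O(r^{-2})$. So Lemma~\ref{le:fix} gives
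\begin{equation}\label{eq:reg}
\Pb^{(n)}\left(x\text{ is not $(r,L)$-regular},\ h(x)\ge10r\right)\le C(R/r)^6e^{-cL}.
\end{equation}
Let $\mathcal D(x)$ be the subdisk that is obtained after the removals of the first step of row $r$. It contains $x$, and its path is row $r$ without at most $k$ vertices.

\begin{lemma}\label{le:jump}
Let $r$ be large, and let $c,c'$ be corners with $d(c,c')\le\delta r/(2k+3)$. Let $x$ be $(r,L)$-regular with $h(x)\ge10r$ and $|h(x)-h(c)-4r|\le r/2$. If the dual path from $c$ to $c'$ enters and leaves $\mathcal D(x)$ through the edges $e_1$ and $e_2$, then these edges are joined by a chain of $O(L)$ links. Each link is an edge, or a path of length at most $2r$ in the spanning tree.
\end{lemma}

\begin{proof}
A shortest path $\Gamma$ from $c$ to $c'$ is too low to meet $\mathcal D(x)$. The edges $e_1,e_2$ split the boundary vertices of $\mathcal D(x)$ into two parts. Take one vertex from each part. Their lines and a curve through the interior of $\mathcal D(x)$ form a closed curve. By Lemma~\ref{le:geo}(b) the dual path crosses it an odd number of times. So $\Gamma$ meets one of the two lines. As the two vertices were arbitrary, there is one part $J$ such that $\Gamma$ meets the line of every vertex of $J$.

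The projection of $\Gamma$ to $H$ has length less than $\delta r$, and it stays strictly between the rows $r$ and $7r$. Suppose that $J$ contains an interval of width $Lr^2$, and hence two barriers. The projection meets both sides of the first barrier. So it crosses this barrier, or it goes round the other way and crosses the second one. Both are impossible.

Thus $J$ consists of at most two intervals of width less than $Lr^2$, and it has at most $2C_1L$ images under $\ph^r$. In each interval the vertices with the same image are consecutive, and they are joined by a path of length at most $2r$ in the tree.
\end{proof}

\begin{lemma}\label{le:cont}
Almost surely the following holds for all small $\eps$, where $\ell=\log(1/\eps)$.
\begin{enumerate}[(a)]
\item $|Z_s-Z_t|\le\eps/4$ whenever $|s-t|\le\eps^5$.
\item Every segment of $\mathcal T$ of length at most $\eps^2$ has $D^*$-diameter at most $\eps\ell^3$.
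\item If $Z\ge\eta-\eps$ on a segment of $\mathcal T$, then its points with $Z\le\eta+4\eps$ are covered by at most $\ell^2$ subsegments of length at most $\eps^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) is the H\"older continuity of $Z$ of any order below $1/4$.

(b) By \cite{Cr}, all balls of radius $\eps^2$ in $\mathcal T$ have mass between $c\eps^4/\ell$ and $C\eps^4\ell$. So $O(\ell^2)$ subtrees of height at least $\eps^2$ are attached to the segment. Given two points of the segment, take a time interval between them and delete the intervals of these subtrees, whose endpoints have $D^*=0$. The remaining intervals stay within distance $\eps^2$ of the segment. By Dudley's bound $Z$ oscillates by $O(\eps\sqrt\ell)$ on each of them, and this bounds the $D^*$-distance of their endpoints.

(c) Along a fixed segment, $Z$ is a Brownian motion. Each time it is below $\eta+5\eps$, it goes below $\eta-2\eps$ within length $\eps^2/2$ with probability at least $c$. So the claim, with these wider margins, fails with probability at most $e^{-c\ell^2}$. Up to its two ends of length $\eps^2$, every segment is part of a segment between two points of an $\eps^2$-net. So polynomially many segments, starting points and levels suffice. We conclude with the Borel--Cantelli lemma.
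\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:log}]
For dyadic $\eps$ let $r=\lfloor\eps\gamma R\rfloor$ and $L=\lceil\ell^2\rceil$. By \eqref{eq:reg}, the irregular corners of height at least $10r$ have mass less than $\eps^5$, except with probability $C\eps^{-11}e^{-c\ell^2}$. By the lemmas of Fatou and Borel--Cantelli, almost surely for every small $\eps$ this bound on the mass holds for infinitely many $n$. We work along these $n$.

Let $D(s,t)\le\delta\eps/(2k+4)$. If $Z_s\le7\eps$, then $D^*(s,t)\le Z_s+Z_t\le15\eps$. So assume that $Z_s>7\eps$. We have $K(s,t)\ge Z_s-\eps$. By Lemma~\ref{le:cont}(c) the points of $[\![s,t]\!]$ with $Z\le Z_s+4\eps$, which include both ends, are covered by at most $\ell^2$ short subsegments.

Consider a gap between these subsegments. It lies in an excursion of $Z$ above $Z_s+4\eps$. Among the corners within time $\eps^5$ of the start of this excursion there is a regular corner $x$. By Lemma~\ref{le:cont}(a), the boundary of $\mathcal D(x)$ has rescaled height at most $Z_s+3.25\eps+o(1)$. The faces of the dual path that approximate the excursion are connected to $x$ above this height, so they lie in $\mathcal D(x)$.

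Now apply Lemma~\ref{le:jump}. The edges $e_1,e_2$ converge along a subsequence to points of $[\![s,t]\!]$ that lie in the short subsegments, one before and one after the gap. A link that is an edge has $D^*$-length $o(1)$ by Lemma~\ref{le:chord}. A link in the spanning tree has $D^*$-length at most $2\eps+o(1)$, by the definition of $D^*$. So the two limit points are at $D^*$-distance $O(L\eps)$.

We can therefore go from $s$ to $t$ with at most $\ell^2$ such jumps and at most $\ell^2$ moves inside short subsegments. By Lemma~\ref{le:cont}(b) this gives $D^*(s,t)\le C\eps\ell^5$.
\end{proof}

\section{Proof of Theorem~\ref{Th1}}\label{sec:proof}

By Lemma~\ref{le:chord} and Proposition~\ref{prop:log}, $D$ is a metric on $\mathcal S$ that induces the same topology as $D^*$. It is geodesic, being a limit of graph distances. We will show that $D=D^*$. Then $D_n/(\gamma R)\to D^*$ uniformly, and the correspondence $c(t)\leftrightarrow t$ gives the theorem.

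In this section balls and geodesics refer to $D^*$, unless we say otherwise. Let $\mathcal Y$ be an infinite independent sample from $\mathrm{vol}$. We use the following almost sure properties of the Brownian sphere.
\begin{enumerate}[({B}1)]
\item Any two points of $\mathcal Y$ are joined by a unique geodesic, and $o$ has the same role as a point of $\mathcal Y$ \cite{LG10}. If $y,y',y''\in\mathcal Y$, then for almost every point of the geodesic from $y'$ to $y''$, some geodesic from this point to $y$ meets it in a second point. In fact the exceptional set has dimension less than $1$ \cite[Section~2.3]{Mi}.
\item If geodesics converge to a geodesic in the Hausdorff distance, then they eventually contain its middle third. Every geodesic contains a subarc of a geodesic between two points of $\mathcal Y$ \cite[Theorems~1.1 and~1.7]{MQ}.
\item Consider the infinite measure on Brownian spheres of free volume with two random points $x,y$. The \emph{hull} of a given radius is the complement of the component of $y$ in the complement of the closed ball around $x$. Let $Y_t$ be the boundary length of the hull of radius $D^*(x,y)-t$. Then $Y$ is an excursion of a $3/2$-stable continuous-state branching process. The region between the hulls at times $t$ and $t+w$ is a \emph{band} of width $w$. Given everything outside the hull at time $t$, the law of the band with its inner metric depends only on $Y_t$ and $w$. It is invariant under scaling, with boundary lengths scaling like squares of distances \cite{MS}, \cite[Section~2]{MQ}.
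\end{enumerate}

\begin{lemma}\label{le:slope}
Almost surely there is no geodesic $\sigma$ of positive length, with a $1$-Lipschitz function $f$ on $\mathcal S$, such that the following holds: $f\circ\sigma$ is $\vartheta$-Lipschitz for some $\vartheta<1$, and from every point of $\sigma$ there starts a non-trivial geodesic along which $f$ decreases at unit speed.
\end{lemma}

\begin{proof}
By (B2) we may assume that $\sigma$ is part of a geodesic between two points of $\mathcal Y$. Let $\mathcal Y'$ be the countable set of points with a rational parameter on all such geodesics.

Fix $t$, and let $x$ be the endpoint of a descending geodesic from $\sigma(t)$. Take $y_i\in\mathcal Y$ with $y_i\to x$. Along a subsequence, geodesics from $\sigma(t)$ to $y_i$ converge to a geodesic from $\sigma(t)$ to $x$, and $f$ decreases at unit speed along this limit. By (B2) there are $y\in\mathcal Y$ and $y'\in\mathcal Y'$ such that $y'$ lies on this limit and on a geodesic from $\sigma(t)$ to $y$. Hence
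\[
f(\sigma(t))-D^*(y,\sigma(t))=f(y')-D^*(y,y').
\]
There are countably many pairs $(y,y')$, so one of them satisfies this identity on a set of $t$ of positive measure. Almost everywhere on this set, the derivative of $D^*(y,\sigma(t))$ lies in $[-\vartheta,\vartheta]$. But by (B1) it is $\pm1$ almost everywhere.
\end{proof}

Fix $\vartheta<1$. We call a band of width $w$ \emph{$\eps$-bad} if it contains a point $x_0$ at distance at least $w/2$ from its boundary, and there are a map $\sigma:[0,w/40]\to\bar B(x_0,w/20)$ and a $1$-Lipschitz function $f$ on $\bar B(x_0,w/10)$ such that
\begin{itemize}
\item $\left|D^*(\sigma(t),\sigma(t'))-|t-t'|\right|\le\eps w$ and $|f(\sigma(t))-f(\sigma(t'))|\le\vartheta|t-t'|$ for all $t,t'$;
\item from every point of $\bar B(x_0,w/20)$ there starts a geodesic of length $w/20$ along which $f$ decreases at unit speed.
\end{itemize}
This property depends only on the inner metric of the band, and it is invariant under scaling. If a band were $\eps$-bad for all $\eps$, then by the Arzel\`a--Ascoli theorem it would contradict Lemma~\ref{le:slope}. So for a fixed ratio $w/\sqrt{Y_t}$, the probability of being $\eps$-bad tends to $0$ as $\eps\to0$.

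\begin{lemma}\label{le:bands}
There are $A,\eps>0$ such that almost surely the following holds for all small dyadic $r$. For all $x,y$ with $D^*(x,y)\ge r^{9/8}$ there are points $x',y'$ within distance $r^3$ of $x,y$ with the following property. For at least half of the dyadic numbers $\ell\in[r^{7/4},r^{5/4}]$, there is a band around $x'$ with respect to $y'$ that is not $\eps$-bad, has width at least $\ell/(2A)$, and has its radii in $[\ell/3,\ell]$.
\end{lemma}

\begin{proof}
By scaling we may work under the measure in (B3). Let $J\sim\frac12\log_2(1/r)$ be the number of values of $\ell$. Fix a multiple $t\ge r^{9/8}/2$ of $r^3$, and consider the event that $Y$ dies in $(t-r^3,t]$. Put $X_\ell=Y_{t-\ell}/\ell^2$. If $1/A\le X_\ell\le A$, we use the band that starts at time $t-\ell$ and has width $\sqrt{Y_{t-\ell}/(4A)}\in[\ell/(2A),\ell/2]$. On our event, a value $\ell$ can fail only in one of three ways:
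\begin{enumerate}[(i)]
\item $X_\ell>A$;
\item $X_\ell<1/A$ and $Y_{t-\ell/2}>0$;
\item $1/A\le X_\ell\le A$ and the band is $\eps$-bad.
\end{enumerate}
Given the past at time $t-\ell$, cases (ii) and (iii) together have probability at most $p=C/A+o_\eps(1)$, and they are decided by time $t-\ell/2$.

For (i), recall that $\E[e^{-\theta Y_{s+s'}}\mid Y_s]=\exp(-Y_s(\theta^{-1/2}+as')^{-2})$ for a constant $a$. Let $\alpha=a^{-2}(4/9-1/4)$. Induction from the smallest $\ell$ upwards gives
\[
\E\Big[e^{\alpha\sum_{\ell'\le\ell}X_{\ell'}}\mathbf 1_{Y_t=0}\,\Big|\,Y_{t-\ell}\Big]\le\exp\left(-Y_{t-\ell}(2a\ell)^{-2}\right)\le1 .
\]
Survival up to the first of these times has measure $O(r^{-9/4})$. So the event that more than $J/2$ values fail has measure at most
\[
Cr^{-9/4}\left(e^{-\alpha AJ/4}+2^Jp^{J/4}\right).
\]
This is $O(r^{31})$ if we choose first $A$ large and then $\eps$ small. We sum over the $O(r^{-4})$ values $t\le1/r$, and over all pairs among the first $r^{-13}$ points of $\mathcal Y$. For small $r$ the diameter is less than $1/r$, and by the H\"older continuity of $Z$ these points form an $r^3$-net. The Borel--Cantelli lemma completes the proof.
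\end{proof}

\begin{proof}[Proof that $D=D^*$]
Let $\Lambda(r)$ be the maximum of $D^*/D$ over all pairs with $D\ge r$, and suppose that $\Lambda(r_0)>1$ for some $r_0$. Choose a rational $\vartheta<1$ with $\vartheta^2\Lambda(r_0)\ge1$, and take $A,\eps$ from Lemma~\ref{le:bands}. By Proposition~\ref{prop:log} we have $\Lambda(r)=O(\log^5(1/r))$. So there are arbitrarily small dyadic $r$ with $\Lambda(r^2)\le64\Lambda(r)$. Fix such an $r$ and write $\Lambda=\Lambda(r)$, so that $\vartheta\Lambda\ge1/\vartheta$.

By subdividing a $D$-geodesic between an extremal pair, we obtain a $D$-geodesic $\Gamma:[0,T]\to\mathcal S$ with $r\le T<2r$ and $D^*(\Gamma(0),\Gamma(T))\ge\Lambda T$. Put $I=1/r$, $\eta=T/I\ge r^2$ and $x_i=\Gamma(i\eta)$, and extend this sequence by constants to all integers $i$. Then $D^*(x_i,x_{i+1})\le64\Lambda\eta$.

\emph{A point from which $\Gamma$ escapes linearly.} The sequence $D^*(x_i,x_I)+\vartheta\Lambda i\eta$ decreases by at least $(1-\vartheta)\Lambda T$ between $0$ and $I$, and by at most $64\Lambda\eta$ at each step. So at least $(1-\vartheta)I/64$ of its terms are at least as large as all later ones. For these indices $i$,
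\begin{equation}\label{eq:esc}
D^*(x_i,x_{i'})\ge\vartheta\Lambda(i'-i)\eta\qquad(i\le i'\le I).
\end{equation}
We have $Z=D(o,\cdot)$, so only $o(I)$ indices satisfy $Z(x_i)\le r^{9/8}$. Hence at least $cI$ indices satisfy \eqref{eq:esc}, $i\le(1-c)I$ and $Z(x_i)>r^{9/8}$.

\emph{Most scales are straight.} Let $B$ be a large power of two. For dyadic $s$ let $v(i,s)=D^*(x_i,x_{i+s})/(s\eta)$, and for $s\ge B$ let
\[
\beta(i,s)=\frac1B\sum_{l<B}v(i+ls/B,s/B)^2-v(i,s)^2 .
\]
By the triangle inequality,
\begin{equation}\label{eq:beta}
\frac1B\sum_{l<B}\left(v(i+ls/B,s/B)-v(i,s)\right)^2\le\beta(i,s).
\end{equation}
The sum of $\beta(i,s)$ over all integers $i$ and dyadic $s\ge B$ telescopes, and it is at most $(64\Lambda)^2I\log_2B$. So one of the $cI$ indices above satisfies $\sum_s\beta(i,s)\le C\Lambda^2\log B$. For this $i$ we have $\beta(i,s)\le\Lambda^2/B^2$, except for a number of values $s$ that is bounded independently of $r$.

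Apply Lemma~\ref{le:bands} to $x=x_i$ and $y=x_I$. If $r$ is small, we can choose an $\ell$ whose band is not $\eps$-bad, such that the dyadic $s$ with $4\ell\le\vartheta\Lambda s\eta<8\ell$ is not exceptional. Here $B\le s\le I-i$. Let $v=v(i,s)\ge\vartheta\Lambda$. By \eqref{eq:beta} and the triangle inequality,
\begin{equation}\label{eq:str}
\left|D^*(\Gamma(t),\Gamma(t'))-v|t-t'|\right|\le C\ell/B\qquad\text{for }t,t'\in[i\eta,(i+s)\eta].
\end{equation}
The times between the points $x_i$ cause only an error $O(r^2\log^5(1/r))$, by Proposition~\ref{prop:log}.

\emph{The band is bad.} Let $w$ be its width, and let $t_0$ be the last time at which the distance of $\Gamma$ from $x'$ equals the middle radius of the band. By \eqref{eq:esc} we have $i\eta<t_0<(i+s/2)\eta$. After $t_0$ the curve stays further away from $x'$ and ends next to $y'$. So $x_0=\Gamma(t_0)$ lies in the band, at distance at least $w/2$ from its boundary.

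Put $\sigma(t)=\Gamma(t_0+t/v)$ and $f=Z$. Since $Z$ is $1$-Lipschitz for $D$, the function $f\circ\sigma$ is Lipschitz with constant $1/v\le\vartheta$. Since $Z(x_i)>r^{9/8}$, the geodesics towards $o$ provide the required descending geodesics. If $B$ is large in terms of $A$ and $\eps$, then \eqref{eq:str} shows that the band is $\eps$-bad. This is a contradiction. Hence $D=D^*$, and Theorem~\ref{Th1} is proved.
\end{proof}

\section{Examples}\label{sec:ex}

\begin{example}[Example~\ref{ex1} continued]
{\rm For $Q=u+\alpha_0+\alpha_0^2+\alpha_k$ all $M_p$ are non-zero. The equation for $M_p$ involves $M_{p+k}$ and all $M_i$ with $i\le p$, so (A1) and (A2) hold. Because of the monomial $\alpha_0$, every $M_p$ is a power series in $z/(1-z)$ with non-negative coefficients, and (A3) follows. The last argument applies whenever $Q$ contains this monomial and no $M_p$ vanishes. Apart from the outer face, $\m_n$ consists of triangles and digons.}
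\end{example}

\begin{example}[Example~\ref{ex2} continued]
{\rm Let $Q=\Phi(u+\alpha_1)$, so that every word of length at most $3$ in $u$ and $\alpha_1$ has weight $1$. By the solution method for $k=1$ \cite[Section~2]{DH}, we have $M_0'=Q(u_1,f_1)$, where $u_1=zQ_{\alpha_1}(u_1,f_1)$ and $f_1=zQ_u(u_1,f_1)$. With $T=u_1+f_1$ this reads
\begin{equation}\label{eq:T}
zM_0'(z)=z\Phi(T),\qquad T=2z\Phi'(T).
\end{equation}
The words $\alpha_1$, $u\alpha_1$ and $uu\alpha_1$ change the flux by $-1$, $0$ and $1$, and $T$ has a unique dominant singularity. So (A1)--(A3) hold.

We now identify the limit of $(Z_n,K_n)$, which completes the proof of Proposition~\ref{prop:snake}. The coding is a special case of the one in \cite{DS}. The base of every node other than the root is a tree edge. Each triangle has one side that is a tree edge, and through its other two sides it joins two node faces, at a letter $\alpha_1$ and at a letter $u$. So, without the outer face, the dual tree is a plane tree on the $n$ nodes, with degrees at most $3$ and with oriented edges. Each node has a \emph{bud}, its base, in one of its corners. Each edge carries the tree edge of its triangle, on a side determined by the orientation.

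Going around this tree in a suitable direction, the height increases by $1$ at each such side, and decreases by $1$ at each bud except that of the root. The two sides of the tree edges are matched like parentheses. By the cycle lemma the root is the unique unmatched bud, so the decorated tree determines the term. The decorated trees with a marked node have the generating function $z\Phi(T)$. By \eqref{eq:T}, every decorated tree therefore occurs exactly once.

Root the tree at a uniform leaf and delete this leaf. The number of leaves is exponentially concentrated, so up to $o(1)$ in total variation we obtain a critical Galton--Watson tree conditioned on its size. A node with $d\le2$ children has weight $(d+1)2^d$. Its bud is in a uniform corner, and the orientations are independent and uniform. A complete subtree, together with its edge, does not change the height. So the height at the entrance of the $i$-th child differs from the height at the entrance of the node by
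\[
\mathbf 1\{\text{the tree edge is met on the way in}\}-\mathbf 1\{\text{the bud precedes the child}\}.
\]
The means are $\frac12-\frac i{d+1}$, and their sum over $1\le i\le d$ is zero.

By \cite[Theorem~1]{Ma}, a conditioned critical Galton--Watson tree with bounded degrees and bounded, globally centred, non-zero displacements has contour and label processes that converge jointly to $\mathbf e$ and to Brownian motion indexed by $\mathcal T$, up to constant factors. The minima of the labels along paths of the tree converge with them \cite{MM}. Our time parameter differs from the contour time by $O(\text{height of the tree}/n)$. Shifting the time to the minimum and using Lemma~\ref{le:geo}(c), we find that $(Z_n,K_n)/R$ converges to a multiple of $(Z,K)$.}
\end{example}

\end{document}
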